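# Recursive Sketching for Frequency Moments of Every Order

Claude

*Autonomous unpublished manuscript*

**Abstract**

Braverman and Ostrovsky showed how to approximate $F_k$, $k>2$, in one pass with $O(k^2\epsilon^{-2-4/k}n^{1-2/k}g_t(n)\log m\log(nm))$ bits, where $g_t$ is an iterated logarithm. The sharpest later bounds fix $k$, and do not explain how polynomial space for $k>2$ turns into logarithmic space at $k=2$. We prove upper and lower bounds, with absolute constants, for all real $k\ge 2$ at once. Let $T=\epsilon n^{1/k}/k$, $B=n\log(1+T^{-2})$ and $\Lambda=2+\min\{1/(k-2),\log(1+T)\}$. For insertion-only streams, $\Omega(B\Lambda)$ bits are necessary, and $O(B\Lambda\log^2\Lambda)$ bits suffice up to an additive polylogarithmic term. When $T\ge1$ we have $B=\Theta(k^2\epsilon^{-2}n^{1-2/k})$. Thus the factor $k^2$ is optimal, and the leading constant has a pole at $k=2$ whose order is one, up to logarithms. The bounds match when $k$ is bounded away from $2$, and are always within a factor $O((\log\log n)^2)$, apart from the additive term.

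# 1 Introduction

We work in the streaming model of Alon, Matias and Szegedy [1].

**Definition 1.1.** *A* stream *is a sequence of at most $m$ updates, each an element of $[n]$. The* frequency *$f_i$ is the number of updates equal to $i$. There are no deletions.*

**Definition 1.2.** *Let $F_k=\sum_i f_i^k$. An algorithm* approximates *$F_k$ if, after one pass, it outputs $(1\pm\epsilon)F_k$ with probability at least $2/3$.*

For $k\ge2$ the main known results are the following.

- $k=2$: The sketch of [1] uses $O(\epsilon^{-2}\log(nm))$ bits. M. Braverman and Zamir [4] proved a lower bound of $\Omega(\epsilon^{-2}\log(\epsilon^2n))$.

- $k>2$ **[Lower bounds:]** The bound $\Omega(n^{1-2/k})$ comes from multiparty disjointness [3, 8, 15]. Ganguly [11] proved $\Omega(k^2\epsilon^{-2}n^{1-2/k}/\log n)$. Woodruff and Zhou [20] proved $\Omega(\epsilon^{-2}n^{1-2/k})$ for constant $k$ and $\epsilon=\Omega(n^{-1/k})$.

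- $k>2$ **[Upper bounds:]** Indyk and Woodruff [14] obtained the exponent $1-2/k$. The recursive sketch of V. Braverman and Ostrovsky [6] gives the bound quoted in the abstract; see also [2]. For constant $k$, Ganguly [12] uses $O(n^{1-2/k}(\epsilon^{-2}+\epsilon^{-4/k}\log n))$ words, and Woodruff, Xie and Zhou [19] recently gave a simple algorithm with the same dependence on $\epsilon$ up to logarithms. These sketches also allow deletions. Without deletions, V. Braverman, Katzman, Seidell and Vorsanger [5] use $O(n^{1-2/k})$ bits for constant $\epsilon$ and constant $k>3$.

**Main Technical Challenge:** Algorithms for large moments rely on geometric series with ratio $2^{-\Theta(k-2)}$. One series runs over sampling levels, another pays for the correction of bias, and a third bounds the sizes of signatures and counters. For fixed $k$ these cost only constants. As $k$ approaches $2$, each has about $1/(k-2)$ significant terms, and a direct construction pays their product. We show that one such factor is necessary and that the others can be reduced to logarithms.

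**Our Results:** Let $k\ge2$ be real and $0<\epsilon\le 1/10$. With $1/0=\infty$, put

$$T=\frac{\epsilon n^{1/k}}{k},\qquad B=n\log(1+T^{-2}),\qquad \Lambda=2+\min\Big\{\frac1{k-2},\ \log(1+T)\Big\},$$

and let $\ell=\min\{\Lambda,\log(k/\epsilon)\}$ and $N=nmk/\epsilon$. Theorem 5.2 approximates $F_k$ with

$$O\big(B\Lambda\log\Lambda\log\ell+\log^{O(1)}N\big)$$

bits. Theorem 6.5 shows that $\Omega(B\Lambda)$ bits are necessary once $m\ge Cn(1+1/T)$. All constants are absolute. Apart from the additive term, this has three consequences.

- If $k$ is bounded away from $2$, the space is $\Theta\big(n\log(1+k^2\epsilon^{-2}n^{-2/k})\big)$. Here $k$ may grow with $n$.
- If $2<k\le 5/2$ and $\epsilon$ are fixed and $n\to\infty$, the coefficient of $\epsilon^{-2}n^{1-2/k}$ lies between $\frac{c}{k-2}$ and $\frac{C}{k-2}\log^2\frac1{k-2}$. In particular, no bound $O(\epsilon^{-2}n^{1-2/k})$ holds uniformly in $k$.
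- The pole is cut off when $k-2$ reaches $1/\log T$. At $k=2$ our lower bound is that of [4].

We do not obtain a $\Theta$-bound as $k\to2$. The remaining factor is $\log\Lambda\log\ell$, which is $O(\log\Lambda)$ for constant $\epsilon$. We also make no claim about update time.

**Informal Ideas:** We keep the recursion of [6], but observe that it does not need accurate estimates of heavy elements. Each estimate is multiplied by a fresh random sign, so a biased estimate only adds variance. This is a form of multilevel Monte Carlo [13], which is used for moments in [19]. Level $j$ may therefore miss about $2^{-j/k}\epsilon F_k^{1/k}/k$ occurrences of an element; this is the scaling of precision sampling [2]. Summing the cost over the levels gives the one factor $\Lambda$ that we pay.

To notice an element early, we sample occurrences and hold them while they keep recurring, as in [10, 7]. Following [5], we store short signatures relative to a hashed pool of elements. Our new step makes a signature of $O(\log b)$ bits suffice for an element seen $2^b$ times. A clock that advances when memory would fill up, in the spirit of [16], turns the average space into worst-case space. We run this detector at $O(\log\ell)$ time scales, so that an element cannot be noticed late at many levels at once.

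The lower bound adapts the multi-scale argument of [4] to $k>2$ and to a universe of size $n$.

## 1.1 Roadmap

Section 2 treats the recursion with noisy estimates, and Section 3 builds the detector. Section 4 estimates frequencies at all levels. Section 5 proves the upper bound and Section 6 the lower bound.

# 2 Recursive Sketches with Noisy Estimates

Logarithms are binary, and $C,c$ denote absolute constants that may change from line to line. "Whp" means with probability $1-N^{-C}$, where $C$ is as large as needed. Each hash function is $O(\log N)$-wise independent, and different hash functions are independent. We write $\|X\|_r=(E|X|^r)^{1/r}$ for a random variable $X$. We use two standard facts.

- *Tail bound* [18]. A sum of $O(\log N)$-wise independent variables in $[0,M]$ with total mean $\mu$ is whp at most $2\mu+O(M\log N)$.
- *Set encoding.* For any $Z\ge2$, a subset of $[M]$ of size $y$ can be stored in $O((y+M/Z)\log Z)$ bits.

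Let $h^1,\dots,h^J:[n]\to\{0,1\}$ be uniform hash functions. Put $U_0=[n]$ and $U_{j+1}=\{i\in U_j:h^{j+1}_i=1\}$. Given estimates $w_{ij}$ of numbers $v_i$, for $i\in U_j$, the recursion of [6] is

$$Y_J=\sum_{i\in U_J}w_{iJ},\qquad Y_j=2Y_{j+1}+\sum_{i\in U_j}(1-2h_i^{j+1})w_{ij}.\tag{1}$$

**Lemma 2.1.** *Suppose that $w_{iJ}=v_i$ and $w_{ij}-v_i=\alpha_{ij}+\beta_{ij}$. Suppose also that $\alpha_{ij},\beta_{ij}$ depend only on $h^1,\dots,h^j$ and on randomness independent of $h^1,\dots,h^J$. Then*

$$E\Big|Y_0-\sum_iv_i\Big|\le\sum_{i,j}E\big[|\alpha_{ij}|\ \big|\ i\in U_j\big]+\Big(\sum_{i,j}2^jE\big[\beta_{ij}^2\ \big|\ i\in U_j\big]\Big)^{1/2}.$$

*Proof.* The sums $\sum_{i\in U_j}v_i$ satisfy (1) with $v_i$ in place of $w_{ij}$. Hence

$$Y_0-\sum_iv_i=\sum_{j<J}2^j\sum_{i\in U_j}(1-2h_i^{j+1})(\alpha_{ij}+\beta_{ij}).$$

Recall that $\Pr(i\in U_j)=2^{-j}$. Bound the $\alpha$-terms by the triangle inequality. The $\beta$-terms are pairwise uncorrelated because of their signs, so their second moments add. □

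**Fact 2.2.** *Let $\gamma$ be nondecreasing, with $\gamma(0)=0$ and $\gamma(\lambda x)\le\lambda^3\gamma(x)$ for $\lambda\ge1$. Suppose that $\gamma(x)/x^2$ varies by at most a factor $\log^{O(1)}N$. On a stream of length $N^{O(1)}$ with frequencies $g_i$, one can maintain $\sum_i\gamma(g_i)$ within a factor $2$, whp at all times, using $\log^{O(1)}N$ bits.*

*Proof.* By [6, Theorem 4.2], it suffices to find and approximate the terms that hold a $1/\log^{O(1)}n$ fraction of the sum, in each of $O(\log n)$ substreams. Such a term also holds a $1/\log^{O(1)}N$ fraction of $F_2$, so Count-Sketch [9] does this. Take the median of $O(\log N)$ copies. □

We also need a variant of the Morris counter [17] with additive error.

**Lemma 2.3.** *For $\delta>0$ there is a counter whose value after $t$ increments is an integer $v\in[t-\xi,\,t+\omega]$, stored in $O(\log(2+v/\delta))$ bits. Here $\xi,\omega\ge0$ depend only on the counter's coins, $\|\xi\|_4=O(\delta)$, and $\Pr(\omega>x)\le e^{-cx^2/\delta^2}$. The counter is exact if $\delta\le1$.*

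*Proof.* Let $d_z=\lceil\delta(z+1)^{-2/3}\rceil$. In state $z$ the value is $v=\sum_{y<z}d_y$, and an increment moves to state $z+1$ with probability $1/d_z$. Since $v\ge\delta z^{1/3}$, the space bound holds.

Let $X_y$ be the geometric waiting time in state $y$, and let $M_z=\sum_{y<z}(d_y-X_y)$. We may take $\omega=\sup_zM_z$ and $\xi=\delta+\sup_z|M_z|$. Terms with $d_y=1$ vanish, and the others satisfy $\sum d_y^2=O(\delta^2)$. Doob's inequality bounds $\|\xi\|_4$. For $\lambda\ge0$, the inequality $e^{-x}\le1-x+x^2/2$ on $x\ge 0$ gives $Ee^{\lambda(d_y-X_y)}\le e^{\lambda^2d_y^2}$. The maximal inequality then bounds the tail of $\omega$. □

# 3 Detecting Heavy Elements with Short Signatures

In this section $g$ is the frequency vector of a stream of length $N^{O(1)}$, and $g_i(W)$ counts $i$ in a part $W$ of the stream. Define

$$\phi_\Delta(x)=x^2\log\log(4+\min\{x,\Delta\}).$$

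Until Theorem 3.8, assume that $\Delta=2^{b^*}\le N^{O(1)}$ and $\sum_i\phi_\Delta(g_i)\le S\Delta^2$, where $S\ge\log^CN$. Put $K=S\Delta$. The integers $b=0,\dots,b^*$ are called *stages*.

## 3.1 The Clock

Each update is stamped with the current *tick* of a clock. A *$b$-block* is an aligned interval of $2^b$ ticks, and $I^-,I^+$ denote the blocks before and after a block $I$. Let $R_b$ consist of the updates read so far in the current $b$-block and the two before it. Put

$$\gamma_b(x)=x\min\{1,x/2^b\}^2\log(b+2)+\frac{x^2}{2^b(b+1)^2},\qquad \Gamma=\sum_b\sum_i\gamma_b(g_i(R_b)).$$

We estimate $\Gamma$ by Fact 2.2, starting a fresh estimator at each block. After each update, the clock advances for as long as the estimate exceeds $K$.

**Lemma 3.1.** *Whp the clock makes $O(\Delta)$ ticks, and $\Gamma=O(K)$ at all times.*

*Proof.* Before an update we have $\Gamma\le2K$. Since $\gamma_b(x+1)\le8\gamma_b(x)+\gamma_b(1)$, we have $\Gamma=O(K)$ after it. Advancing the clock cannot increase $\Gamma$.

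Whenever the clock advances, $\Gamma\ge K/2$. Each $\gamma_b$ is superadditive, so the sum of $\Gamma$ over all advances is at most $3\sum_i\sum_b2^b\gamma_b(g_i)$. Summing geometric series gives $\sum_b2^b\gamma_b(x)=O(\phi_\Delta(x))$ for integers $x\ge 0$. The number of ticks is therefore $O(S\Delta^2/K)=O(\Delta)$. □

Fix such a clock. Let $P_b=C_0(b+1)$ for a large constant $C_0$, and write $P$ when the stage is clear. If $\lambda\le2^b$ is a power of two and $W$ lies in three consecutive aligned intervals of $\lambda$ ticks, then

$$F_2(W)\le\lambda P_b^2K.\tag{2}$$

Also, at all times,

$$\sum_b\log(b+2)\sum_{i:\ g_i(R_b)\ge2^b/200}g_i(R_b)=O(K).\tag{3}$$

## 3.2 Tests and Lists

**Definition 3.2.** *A* test *at stage $b$, with threshold $x\le2^b$ and width $w$, is a Count-Sketch with $w$ columns and $O(b+1)$ rows whose counters are kept modulo $4x$.*

- *It* fires *at an update of $i$ if, in most rows, the signed counter of $i$ is congruent to a number in $(x/2,3x/2)$.*
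- *It* errs on *$i$ if it fires at one of the first $x/4$ updates of $i$, or fails to fire at the $x$-th.*
- *The* load *of a stream at threshold $x$ is $\sum_i\min\{1,g_i^2/x^2\}$. A test is* overloaded *if its input has load above $w/1000$.*

Suppose a test is not overloaded. At a given moment, other elements shift a given counter of $i$ by $x/4$ or more with probability at most $1/50$. This follows from a union bound over elements with $g_{i'}\ge x$ and Chebyshev's inequality for the rest. We choose the number of rows so that the test errs on $i$ with probability at most $16^{-b}P^{-200}$. A test takes $O((b+1)^2w)$ bits besides its seeds.

We run $G$ independent copies of the following algorithm on the same clock. Here $G$ is a power of two of order $\log^{15}N$. Put $q=1/(G\Delta)$ and $s=qK=S/G$. We ignore the rounding of widths and list sizes.

Let $\lambda_b$ and $\mu_b$ be the largest powers of two not exceeding $\max\{1,2^b/P^6\}$ and $\max\{1,2^b/P^{30}\}$, respectively. Note that $\lambda_{b+1}\in\{\lambda_b,2\lambda_b\}$.

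A *node* is a pair $(b,W)$, where $W$ is an aligned interval of $\lambda_b$ ticks. Its children are the one or two nodes $(b-1,W')$ with $W'\subseteq W$. A hash function *selects* each pair of an element and a node. The selection probability is $q$ at a leaf, $q2^{b-1}$ at a node with one child, and $0$ at a node with two children. These probabilities sum to $q2^b$ over the subtree of $(b,W)$.

An element is *watched* at a node if it is selected somewhere in the node's subtree. It is *eligible* for a $b$-block $I$ if it is watched at a stage-$b$ node inside $I^-\cup I$. This has probability at most $4q2^bP^6$.

---

**Algorithm 3.3.** *One copy*

1. **Lists.** Each $b$-block $I$ has a list, kept during $I\cup I^+$, and its own signature hash $[n]\to[sP^{150}]$. The list holds at most $sP^{10}$ entries. When an element is *offered* to the list, it *creates* an entry for its signature, unless that entry exists or the list is full. An update *matches* the list if its element is eligible for $I$ and its signature is present.

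2. **Entry.** At each node $(b,W)$, run a test on the watched elements, with threshold $2^b$ and width $C(sP^2\lambda_b/2^b+\log N)$. When it fires on $i$, offer $i$ to the list of the current $b$-block.

3. **Promotion** (for $b<b^*$). Each list has $C\log P$ independent *rounds*, and each entry has one bit per round. Consider a round, an aligned interval $W\subseteq I\cup I^+$ of $\mu_b$ ticks, and a power of two $x\in[\mu_b,2^b]$. Sample each element $i$ with probability $x/2^b$, using the round's hash of $(i,W,x)$. Run a test on the matching updates in $W$ of the sampled elements, with threshold $x$ and width $C(sP^{10}\sqrt{\mu_b/2^b}+\log N)$.

   When this test fires on $i$, set the round's bit in the entry of $i$. If at least half of that entry's bits are now set, offer $i$ to the list of the current $(b+1)$-block.

4. **Output.** Report each element that creates an entry at stage $b^*$.

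---

If a list of a block $I'$ promotes an element during a $(b+1)$-block $I$, then $I'^-\cup I'\subseteq I^-\cup I$. Hence every element offered to a list is eligible for it. The offers to a list are independent of that list's own hash functions, and the input of a test is independent of the test's own hash functions.

## 3.3 Analysis

Consider a $b$-block $I$, and let $V=I^-\cup I\cup I^+$. Call the selection *typical* if no entry test is overloaded and, for every block and every power of two $x\le 2^b$,

$$\sum_{i\text{ eligible}}\min\{1,g_i(W)^2/x^2\}\le 8sP^8\,2^b\lambda/x^2+O(\log N).\tag{4}$$

Here either $W=V$ and $\lambda=2^b$, or $W\subseteq V$ is an aligned interval of $\lambda=\mu_b$ ticks. By (2) and the tail bound, the selection is typical whp.

Call $i$ *light* for $I$ if $g_i(I^-\cup I)<2^b/200$, and *heavy* otherwise. Call an eligible $i$ *relevant* if $g_i(V)>\mu_b/4$. For a typical selection, (4) gives the following.

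- At most $sP^{10}/2$ eligible elements are heavy.
- At most $sP^{70}$ elements are relevant, and the eligible elements have load at most $sP^{70}$ in $V$ at threshold $\mu_b$.
- At most $9sP^84^b$ eligible elements occur in $V$.

The *owners* of a list are the first $2sP^{10}$ distinct elements offered to it, or all of them if there are fewer.

**Lemma 3.4.** *Fix the selection and the offers to a list.*

1. *For each $i$, with probability at least $1-4P^{-140}$, all entries are created by owners and no owner other than $i$ has the signature of $i$.*
2. *If the selection is typical, some promotion test of the list is overloaded with probability at most $P^{-60}$.*

*Proof.* A non-owner can create an entry only if at least $sP^{10}$ pairs of owners collide. By Markov's inequality this has probability at most $2P^{-140}$. A given element collides with another owner with probability at most $2P^{-140}$. This proves the first claim.

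For the second, assume that all entries are created by owners. Consider the eligible non-owners that collide with an owner. Their expected load in $V$ at threshold $\mu_b$ is at most $2sP^{-70}$. Except with probability $2P^{-65}$, they therefore add at most $sP^{-5}\le2sP^{10}\sqrt{\mu_b/2^b}$ to the load of every test.

By (4), the sampled owners in a test with threshold $x$ have expected load at most

$$\frac{x}{2^b}\min\Big\{2sP^{10},\ \frac{8sP^82^b\mu_b}{x^2}+O(\log N)\Big\}=O\Big(sP^{10}\sqrt{\mu_b/2^b}+\log N\Big).$$

Apply the tail bound. □

**Lemma 3.5.** *Fix a typical selection. In each list, light elements create at most $sP^{-9}$ entries in expectation. More than $sP^{10}$ distinct elements are offered to the list with probability at most $P^{-19}$.*

*Proof.* Consider the list of a $b$-block $I$. An entry test can offer a light element only by erring. The expected number of such errors is at most $9sP^84^b\cdot2P^6\cdot16^{-b}P^{-200}$.

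At most three lists of stage $b-1$ promote into $I$. Consider one of them, on the event that none of its tests is overloaded. In this paragraph $P=P_{b-1}$. The list runs at most $P^{32}$ tests, so the expected number of elements on which some test errs is at most $sP^{-150}$. Any other element on which a test fires is relevant. The expected number of colliding pairs of relevant elements is at most $sP^{-10}$. Thus, apart from $O(sP^{-10})$ elements in expectation, a promoted element is relevant, has suffered no error, and has set all the bits of its entry itself.

Suppose such an element $i$ is light for $I$. Then in half of the rounds it was sampled for some pair $(W,x)$ with $W\subseteq I^-\cup I$ and $x<4g_i(W)$. In one round this has probability at most $8g_i(I^-\cup I)/2^{b-1}\le0.08$. In half of the rounds it has probability at most $P_{b-1}^{-80}$, and there are at most $sP_{b-1}^{70}$ relevant elements.

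So $O(sP_b^{-10})$ light elements are offered in expectation, outside the event that one of the three lists has an overloaded test. That event has probability at most $P_b^{-50}$. The first claim follows because the list holds at most $sP_b^{10}$ entries. The second follows from Markov's inequality, since at most $sP_b^{10}/2$ eligible elements are heavy. □

**Lemma 3.6.** *At any moment, one copy uses $O(s)$ bits in expectation.*

*Proof.* We have $\lambda_b/2^b\le P^{-6}+2^{-b}$ and $\mu_b/2^b\le P^{-30}+2^{-b}$. So the sizes of the tests form a convergent series, and tests and seeds take $O(s+\log^{O(1)}N)=O(s)$ bits. By set encoding, a list with $y$ entries takes $O((y+sP^{-3})\log P)$ bits. It remains to count entries. Truncate the stream at the given moment.

We claim that a heavy element $i$ is offered to the list of $I$ with probability $O(q\,g_i(I^-\cup I))$. Follow its promotions backwards. They begin, inside $I^-\cup I$ and at some stage $b'\le b$, in one of three ways.

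- *An entry test fires without error.* Then $i$ is watched at a node $(b',W)$ with $g_i(W)>2^{b'}/4$. It is therefore watched at a maximal such node. The maximal nodes have disjoint intervals, so this has probability at most $4q\,g_i(I^-\cup I)$.

- *An entry test errs.* This has probability at most $\sum_{b'}(2^{b+1}/\lambda_{b'})\,q2^{b'}P_{b'}^{-200}=O(q2^b)$.

- *An update matches a list to which $i$ has not yet been offered.* By Lemma 3.4, this has probability at most $\sum_{b'}2^{b+1-b'}\cdot4q2^{b'}P_{b'}^6\cdot4P_{b'}^{-140}=O(q2^b)$.

Atypical selections contribute negligibly. Since $i$ is heavy, the claim follows. For each of the two live lists of stage $b$, the updates in $I^-\cup I$ belong to $R_b$. By (3) and Lemma 3.5, the lists take $O(qK+s)=O(s)$ bits in expectation. □

**Lemma 3.7.** *If $g_i\ge C\Delta$, then with probability at least $1/(8G)$ one copy reports $i$ by its $C\Delta$-th occurrence.*

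*Proof.* Consider only the first $C\Delta$ occurrences of $i$. Call an occurrence *good* if, for every stage $b$, its $(200\cdot2^b)$-th successor exists and is at most $2^b$ ticks later.

At most $200\Delta$ occurrences lack one of these successors. Scan the other bad occurrences from left to right, jumping from each to a successor that is too late. A jump passes $200\cdot2^b$ occurrences and more than $2^b$ ticks. By Lemma 3.1 only $O(\Delta)$ occurrences are bad. For large $C$, at least $\Delta$ are good.

Call a node $(b,W)$ *rich* if $W$ contains at least $2^b$ good occurrences. Every good occurrence lies in a rich leaf. A maximal rich node with $b<b^*$ contains fewer than $2^{b+1}$ good occurrences. Hence $\sum2^b\ge\Delta/2$, summed over the maximal rich nodes. The expected number of selections of $i$ in their subtrees is thus at least $1/(2G)$. By pairwise independence, there is such a selection with probability at least $1/(3G)$. With probability at least $1/(4G)$, the selection is also typical.

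Fix such a selection and a rich node at which $i$ is watched. Let $o$ be the last good occurrence in this node, and let $o_b$ be the $(100\cdot2^b)$-th successor of $o$. We show inductively that, by time $o_b$, the element $i$ has been offered to the list of the $b$-block of $o$ or of the next $b$-block. At the stage of the rich node, this holds unless its entry test errs on $i$.

Suppose it holds at a stage $b<b^*$. Suppose also that neither of the two lists is offered more than $sP^{10}$ elements, has an overloaded test, or has a test that errs on $i$. Then the $100\cdot2^b$ occurrences in $(o_b,o_{b+1}]$ all match one of these lists.

At most $2^{b+1}$ of these occurrences lie in $\mu_b$-intervals that contain fewer than $\mu_b$ of them. For every other interval $W$, take the largest permitted threshold $x$ that does not exceed their number in $W$. Either some $x$ equals $2^b$, or the sampling probabilities of these pairs $(W,x)$ sum to at least $49$. In each round, therefore, $i$ is sampled for one of them with probability at least $48/49$, and that test fires by time $o_{b+1}$. Except with probability $2P^{-80}$, half of the rounds succeed, and the last of these firings promotes $i$. This completes the induction step.

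At stage $b^*$, the element creates an entry unless the list is offered too many elements or the first claim of Lemma 3.4 fails for $i$. All the failure probabilities sum to $O(\sum_bP_b^{-19})\le1/2$. □

**Theorem 3.8.** *Let $1\le\Delta\le N^{O(1)}$ and $S\ge\log^CN$. There is an algorithm $\mathrm{Detect}(\Delta,S)$ with the following guarantees on every stream satisfying $\sum_i\phi_\Delta(\min\{g_i,\Delta\log N\})\le S\Delta^2$.*

1. *Whp it uses $O(S)$ bits at all times.*
2. *If $g_i\ge y$, it reports $i$ by its $y$-th occurrence, except with probability $O((\Delta/y)^4)$.*
3. *Whp it reports $O(S/\log^2(2\Delta))$ distinct elements with $g_i<\Delta/200$.*

*Proof.* First work under the assumptions made at the start of this section. Given the clock, the $G$ copies are independent. Each copy always uses $O(s\log^{11}N)$ bits and reports $O(s\log^{10}N)$ elements. There are $O(1)$ lists at stage $b^*$. Lemmas 3.5 and 3.6 and the tail bound now give claims 1 and 3. By Lemma 3.7, an element is reported by its $C\Delta$-th occurrence with probability at least $1/10$.

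In general, put $H=\Delta\log N$. At most $S/\log^2N$ elements have $g_i\ge H$, and the others have second moment at most $SH^2/\log^2N$. So a Count-Sketch with $O(S/\log^2N)$ columns, $O(\log N)$ rows and $O(S)$ bits has error at most $H/4$, whp at all times. Report and discard each update whose element has estimate at least $3H/4$. Only elements with $g_i\ge\Delta$ are reported in this way, and the remaining stream has frequencies at most $\min\{g_i,H\}$.

On the remaining stream, for $l=0,\dots,O(\log N)$, run $C(l+1)$ independent instances of the algorithm above. They use threshold $2^{l+\lceil\log\Delta\rceil}$ and space parameter $C(l+1)4^{-l}S+\log^{O(1)}N$. Their assumptions hold, and claims 1 and 3 follow by summing over $l$. An element is missed until its $C2^l\Delta$-th occurrence with probability at most $2^{-4l}$, which gives claim 2. □

# 4 A Generic Algorithm

We now estimate $f_i$ for every level $j$ and every $i\in U_j$. Put

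$$p=\min\{k,3\},\qquad\eta=p-2,\qquad T_j=T2^{-j/p},\qquad A=\lceil\tfrac12\log\ell\rceil,\qquad L=F_k^{1/k}.$$

Level $j$ is *sparse* if $T_j>1$, and *dense* otherwise. We replace each update by $n2^A$ copies of it. This multiplies $F_k$ by a known factor and ensures that $Ln^{-1/k}\ge2^A$ for a nonempty stream.

Since $\Lambda\ge\min\{1/\eta,\log(1+T)\}$,

$$\sum_{j\text{ sparse}}(T_j/T)^\eta=O(\Lambda),\qquad (x/T)^\eta\log(T/x)=O(\Lambda)\quad(1\le x\le T).\tag{5}$$

We measure a part $W$ of the stream, in a *unit* $u$, by

$$\Psi_u(W)=\sum_i\psi(f_i(W)/u),\qquad\psi(x)=x^2\Big(1+\frac{\log(1+\min\{x,T\})}{\Lambda}\Big).$$

The function $\psi$ is superadditive. For $\lambda\ge1$ and $\Delta\le T$,

$$\psi(\lambda x)\le\lambda^2\Big(1+\frac{\log\lambda}\Lambda\Big)\psi(x)\le\lambda^3\psi(x),\qquad\psi(x)=O(x^2+x^p),\qquad\phi_\Delta(x)=O(\psi(x)\log\Lambda).\tag{6}$$

The second bound uses $\eta\log(1+x)\le\log(1+x^\eta)$, and the third uses $\log y\le\log\Lambda+y/\Lambda$. In particular, Fact 2.2 applies to $\Psi_u$.

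---

**Algorithm 4.1.** *Frequencies at all levels*

1. **Epochs.** Start with $u=2^A$. Estimate $\Psi_u$ of the whole prefix, for all $O(\log N)$ possible units. After each update, while the estimate for the current unit exceeds $n$, multiply $u$ by $4$ and begin a new epoch.

2. **Segments.** For each scale $a=1,\dots,A$, cut the epoch into segments. Close a segment when the estimate of its $\Psi_u$ exceeds $4^{-a}n$. At scale $0$ the whole epoch is one segment.

3. **Detectors.** For each sparse level $j$ and each segment at each scale $a$, keep every update from $U_j$ independently with probability $2^a/u$. Feed the kept updates to $\mathrm{Detect}(T_j,S_j)$, where $S_j=Cn2^{-j}T_j^{-2}\log\Lambda+\log^CN$.

4. **Counters.** At a sparse level, an element is *held* if a detector of that level has reported it in the current or previous segment of this epoch, at some scale. At a dense level, all of $U_j$ is held. While an element is held, count its updates by Lemma 2.3 with $\delta_j=u2^{-j}\min\{1,T\}$. Discard the counter when the element ceases to be held.

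5. **Carrying.** When an epoch ends, add each counter to a carried value for its element and level. Using the new unit, round this value down to a multiple of $\lceil\delta_j\rceil$. At a sparse level, reset it to zero if it is below $uT_j$.

6. **Output.** Let $\hat f_{ij}$ be the carried value plus the current counter, with missing values taken as zero.

---

Choose $J=O(\log N)$ so that level $J$ is dense and $\delta_J\le1$ in every epoch. Then $\hat f_{iJ}=f_i$. The estimates in steps 1 and 2 are independent of $h^1,\dots,h^J$. We fix an outcome in which all of them are correct.

**Lemma 4.2.** *At all times $\Psi_u(\text{prefix})=O(n)$ and $u=O(Ln^{-1/k})$. A segment at scale $a$ has $\Psi_u=O(4^{-a}n)$, and a closed one has $\Psi_u\ge4^{-a}n/2$. Whp the input of every detector satisfies the hypothesis of Theorem 3.8.*

*Proof.* By (6), one update increases $\Psi_u$ to at most $8\Psi_u+O(4^{-A})$. This gives the bounds on $\Psi_u$. If $u>2^A$, then $\Psi_{u/4}$ of the stream is at least $n/2$. The power-mean inequality and $\psi(x)=O(x^2+x^p)$ then give $u=O(Ln^{-1/k})$.

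For a segment $W$ at scale $a$, put $x_i=2^af_i(W)/u$. Since $a\le\Lambda$, (6) gives $\sum_i\psi(x_i)=O(n)$, and hence $\sum_ix_i=O(n)$. The number $g_i$ of kept updates of $i\in U_j$ is binomial with mean $x_i$, so $E\psi(g_i)=O(x_i+\psi(x_i))$. The sum in the hypothesis therefore has mean $O(n2^{-j}\log\Lambda)$. Its terms are $O(T_j^2\log^3N)$. Apply the tail bound. □

Let $c_{ij}\le f_i$ be the number of occurrences represented by $\hat f_{ij}$. These are the occurrences fed to counters that were neither discarded nor later reset. At most one counter per epoch contributes, and the units grow geometrically. Lemma 2.3 thus gives

$$c_{ij}-\xi\le\hat f_{ij}\le c_{ij}+\omega,\qquad\|\xi\|_4=O(\delta_j),\qquad E\,e^{c\,\omega^2/\delta_j^2}\le2.\tag{7}$$

Here $\xi$ and $\omega$ are sums over the epochs, and $\xi$ includes the rounding errors. They are independent for different elements, and independent of the hash functions and detectors. The same statement holds at every intermediate time.

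**Lemma 4.3.** *Whp Algorithm 4.1 uses $O(B\Lambda\log\Lambda\log\ell+\log^{O(1)}N)$ bits at all times.*

*Proof.* We omit additive polylogarithmic terms. Sparse levels exist only if $T>1$. In that case $S_j=O(B(T_j/T)^\eta\log\Lambda)$. By (5), the detectors of each of the $A+1=O(\log\ell)$ scales use $O(B\Lambda\log\Lambda)$ bits.

*Sparse levels.* We store the carried elements, and the reported sets of two segments per scale. Use set encoding with $Z=(1+T)^4$. Since $\delta_j\ge uT^{-3}$, a counter or carried value takes

$$O\big(\log(1+T)+\log(1+\omega/u)+(f_i/(uT^2))^2\big)$$

bits. The middle term has mean $O(1)$, and the last terms sum to $O(n/T^4)$ per level. Apart from $O(B)$ bits per scale, each stored element therefore costs $O(\log(1+T))$ bits. We shall use $\log(1+T)\le\log(1+x)+\log(T/x)$ for $1\le x\le T$.

Fix a scale and a segment. By Theorem 3.8 and (5), the reported elements with $g_i<T_j/200$ cost

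$$O\Big(B\log\Lambda\sum_j\frac{(T_j/T)^\eta\log(1+T)}{\log^2(2T_j)}\Big)=O(B\Lambda\log\Lambda).$$

For the other elements, let $x_i$ be as in Lemma 4.2 and put $\bar x_i=\min\{T,\max\{1,x_i\}\}$. Given $i\in U_j$, the fourth moment shows that $\Pr(g_i\ge T_j/200)=O(\min\{1,(\bar x_i/T_j)^4\})$. By (7), the same bound holds for the probability of a nonzero carried value, with $x_i=f_i(\text{prefix})/u$.

Since $2^{-j}=(T_j/T)^p$ and $2\le p\le3$, the expected number of levels at which $i$ is stored for either reason is $O((\bar x_i/T)^p)$. By (5), the expected cost of $i$ is

$$O\big((\bar x_i/T)^p\log(1+T)\big)=O\big(\Lambda\psi(\bar x_i)/T^2\big).$$

These costs sum to $O(B\Lambda)$.

*Dense levels.* We store the values in the order of $U_j$, without names. Since $\sum_if_i/u=O(n)$, level $j$ costs $O(n2^{-j}(1+j+\log(1+1/T)))$ bits in expectation. If $T\le1$, the total is $O(B)$. If $T>1$, it is $O(nT^{-p}\log(1+T))=O(B\Lambda)$.

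At each level, every expectation above concerns a sum over elements of $O(\log N)$-wise independent terms of size $O(\log N)$. For the terms $\log(1+\omega/u)$ of running counters, first condition on which elements are held. The tail bound turns these expectations into whp bounds. □

Now fix $i$. Let $e_j=f_i-c_{ij}$ and $\Delta_j=uT_j$, and put $\theta_j=\|e_j\|_2/\Delta_j$, conditioned on $i\in U_j$. At dense levels $e_j=0$. The next lemma says that $\ell$ consecutive levels together have only as much error as one would expect from a single level.

**Lemma 4.4.** *Over any $4^A$ consecutive levels, $\sum_j\theta_j^2=O(1)$.*

*Proof.* First consider the occurrences missed within one epoch. Suppose $i$ occurs $f$ times in it. For each power of two $y\le f/2$, let $I_y$ run from the $y$-th occurrence to the $4y$-th, or to the end of the epoch if $4y>f$. Put $\tau_y=\Psi_u(I_y)/n$. By superadditivity, $\sum_y\tau_y=O(1)$.

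Let $a\le A$ be the largest scale with $4^{-a}>2\tau_y$, and let $a=0$ if there is none. Then $4^{-a}\le8\tau_y+4^{-A}$. By Lemma 4.2, $I_y$ meets at most two segments of scale $a$. One of them contains at least $y/2$ of the occurrences numbered $y$ to $2y$. At least $y2^a/(4u)$ of these are kept, except with probability $e^{-y2^a/(16u)}$.

By Theorem 3.8, $i$ is therefore reported in that segment by its $2y$-th occurrence, except with probability

$$O\big(\Delta_j^4(\tau_y+4^{-A})^2/y^4\big).$$

The whp failure of Lemma 4.2 is absorbed in this bound, even given $i\in U_j$. If $i$ is reported, it is held from its $2y$-th occurrence until the end of $I_y$.

Let $y^*$ be the largest $y$ for which this fails, or $1/2$ if there is none. At most $4y^*$ occurrences are missed in the epoch. Since $\Delta_j\ge2^A$, the mean square of this number, divided by $\Delta_j^2$, is

$$O\Big(4^{-A}+\sum_y\min\Big\{\frac{y^2}{\Delta_j^2},\ \frac{\Delta_j^2\tau_y^2}{y^2}\Big\}\Big).$$

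The numbers $\Delta_j$ form a geometric sequence, so the minimum sums over $j$ to $O(\tau_y)$. The sum over $4^A$ consecutive levels is thus $O(1)$.

Next consider the end of an epoch. Let $g$ be the frequency of $i$ so far, $e$ the number of missed occurrences, and $\Delta_j'=4\Delta_j$ the new threshold. If the carried value is reset, then $g-e<\Delta_j'+\xi$, and the number of missed occurrences becomes $g$. Whether or not it is reset, the new number is at most

$$2e+2\xi+g\cdot\mathbf 1[g\le2\Delta_j'].$$

Divide by $\Delta_j'$, and take the Euclidean norm of the $\|\cdot\|_2$-norms over the $4^A$ levels. The first term gives half of the previous norm. The second gives $O(1)$, because $\delta_j/\Delta_j\le2^{-j}$. The third gives $O(1)$ by a geometric series. Each epoch thus halves the norm and adds $O(1)$, which proves the lemma. □

# 5 Approximating Frequency Moments on Streams

---

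**Algorithm 5.1.** *Recursive $F_k$*

1. Run Algorithm 4.1. Stop if its memory exceeds the bound of Lemma 4.3.
2. Evaluate (1) with $w_{ij}=\hat f_{ij}^{\,k}$, in floating point with $O(\log N)$ significant bits.
3. Output $Y_0$, divided by $(n2^A)^k$ to undo the replication.

---

**Theorem 5.2.** *For every real $k\ge2$ and every $0<\epsilon\le1/10$, one can approximate $F_k$ in one pass using*

$$O\big(B\Lambda\log\Lambda\log\ell+\log^{O(1)}N\big)$$

*bits, including all random seeds. The constants are absolute.*

*Proof.* We show that $E|Y_0-F_k|=O(\epsilon F_k)$ when $\epsilon$ is below an absolute constant, ignoring the memory limit. Replacing $\epsilon$ by $c\epsilon$, Markov's inequality and Lemma 4.3 then give the theorem. By Lemma 4.2,

$$\Delta_j=O\Big(\frac{\epsilon L}{k}2^{-j/p}\Big),\qquad\delta_j=2^{-j}\delta_0,\qquad\delta_0=O\Big(\min\Big\{\frac{\epsilon L}k,\ Ln^{-1/k}\Big\}\Big).$$

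Apply Lemma 2.1 with $v_i=f_i^k$. Write

$$w_{ij}-v_i=(c_{ij}^k-f_i^k)+(\hat f_{ij}^{\,k}-c_{ij}^k).$$

The first difference is at most $kf_i^{k-1}e_j$ in absolute value, and vanishes if $f_i=0$. For $f_i>0$, put $j_i=p\log(L/f_i)$. We assign the first difference to $\alpha_{ij}$ when $j>j_i$. Everything else goes into $\beta_{ij}$.

*Missed occurrences, $j>j_i$.* Since $\theta_j=O(1)$, these contribute $O(kf_i^{k-1}\sum_{j>j_i}\Delta_j)=O(\epsilon f_i^k)$. The total over $i$ is $O(\epsilon F_k)$.

*Missed occurrences, $j\le j_i$.* Put $d=j_i-j$. Using $e_j\le f_i$, we get

$$\sum_{j\le j_i}2^jk^2f_i^{2k-2}\|e_j\|_2^2=O\big(\epsilon^2L^{2+\eta}f_i^{2k-2-\eta}\big)\sum_{j\le j_i}2^{-d\eta/p}\min\Big\{\theta_j,\ \frac k\epsilon2^{-d/p}\Big\}^2.$$

We claim that the last sum is $O(1)$. Split it into runs of $4^A\ge\ell$ levels and apply Lemma 4.4. One of three cases holds.

- If $\ell\ge1/\eta$, the weight $2^{-d\eta/p}$ drops by a constant factor from each run to the next.
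- If $\ell\ge\log(1+T)$, only $O(1)$ runs contain sparse levels.
- If $\ell\ge\log(k/\epsilon)$, then after $O(1)$ runs the term $(k/\epsilon)2^{-d/p}$ is at most $1$ and decays geometrically.

Since $\eta\le k-2$ and $f_i\le L$, the contribution of $i$ is $O(\epsilon^2F_kf_i^k)$. The total over $i$ is $O(\epsilon^2F_k^2)$.

*Counter errors.* By (7), $|\hat f_{ij}^{\,k}-c_{ij}^k|\le k(f_i+\omega)^{k-1}(\xi+\omega)$. By Cauchy–Schwarz, and since $\sum_j2^j\delta_j^2=O(\delta_0^2)$, these errors contribute

$$O(k^2\delta_0^2)\max_j\sum_i\big\|(f_i+\omega)^{2k-2}\big\|_2.$$

It suffices to bound the sum over $i$ by $O(L^{2k-2})$. Choose $\delta=O(\delta_0)$ with $Ee^{\omega^2/\delta^2}\le2$ at every level.

If $f_i\ge k\delta$, then $(f_i+\omega)^{2k-2}\le f_i^{2k-2}e^{2\omega/\delta}$. These elements give $O(\sum_if_i^{2k-2})=O(L^{2k-2})$.

For the other elements, use $(f_i+\omega)^{2k-2}\le(2f_i)^{2k-2}+(2\omega)^{2k-2}$. The first terms sum to at most $4(4k\delta)^{k-2}L^k$. Since $n\delta^k\le(CL)^k$, the norms of the second terms sum to at most

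$$n(Ck\delta^2)^{k-1}\le C'k\,(C'k\delta)^{k-2}L^k.$$

As $k\delta=O(\epsilon L)$, both sums are $O(L^{2k-2})$ when $\epsilon$ is below an absolute constant.

Lemma 2.1 now gives $E|Y_0-F_k|=O(\epsilon F_k)$. □

# 6 A Lower Bound

Consider an algorithm that approximates $F_k$. By constant repetition we may assume that it errs with probability at most $1/100$; let $S$ be its space after this. The algorithm may have free access to a random string. All information quantities are conditioned on that string.

Let $\mathsf h$ denote Hellinger distance. Up to constant factors, $\mathsf h^2$ is at least the square of the variation distance and at most the relative entropy. A fair bit that chooses between two distributions has mutual information $\Omega(\mathsf h^2)$ with the outcome; see [3].

**Fact 6.1** (Jayram [15]). *Suppose that $t$ players, where $t$ is a power of two, each hold one bit and run a private-coin protocol. Let $\Pi_z$ be the distribution of the transcript on input $z$, and let $\mathbf e_1,\dots,\mathbf e_t$ be the unit vectors. Then*

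$$\sum_{s=1}^t\mathsf h^2(\Pi_{\mathbf 0},\Pi_{\mathbf e_s})\ge\tfrac14\,\mathsf h^2(\Pi_{\mathbf 0},\Pi_{\mathbf 1}).$$

The next two lemmas follow the usual method of appending many copies of one element [11, 20]. We give the proofs in order to track $k$.

**Lemma 6.2.** *$S=\Omega(n/(1+T)^2)$.*

*Proof.* Let $t=\Theta(1+T)$ be a power of two with $t\ge C(1+T)$. For each $i$, choose a uniform player $D_i\in[t]$ and a fair bit $Z_i$. Player $D_i$ inserts $i$ once if $Z_i=1$. The players run the algorithm in turn, and $\Pi$ consists of their $t$ memory states. Then

$$tS\ge I(Z;\Pi\mid D)\ge\sum_iI(Z_i;\Pi\mid D).$$

Fix $i$. Make the other $D_{i'}$ public, and regard the other $Z_{i'}$ as private coins. This gives a protocol in which each player inserts $i$ if its input bit is $1$. By Fact 6.1, $I(Z_i;\Pi\mid D)=\Omega(E\,\mathsf h^2(\Pi_{\mathbf 0},\Pi_{\mathbf 1})/t)$.

Append $R=\lceil n^{1/k}\rceil$ copies of $i$. On inputs $\mathbf 0$ and $\mathbf 1$, the moment is $X+R^k$ and $X+(R+t)^k$ respectively, where $X\le R^k$ is binomial with variance at most $n$. The gap is at least $ktR^{k-1}$. This exceeds large multiples of both $\sqrt n$ and $\epsilon R^k$. The algorithm therefore distinguishes the two inputs, so $E\,\mathsf h^2(\Pi_{\mathbf 0},\Pi_{\mathbf 1})=\Omega(1)$. Hence $tS=\Omega(n/t)$. □

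**Lemma 6.3.** *If $T\le1/200$, then $S=\Omega(n\log(1/T))$.*

*Proof.* Let $Q=\lfloor1/(100T)\rfloor$ and $R=\lceil Qn^{1/k}\rceil$. Choose the frequency vector uniformly from $\{0,\dots,Q-1\}^n$. Appending $R$ copies of $i$ increases $F_k$ by $\varphi(f_i)$, where $\varphi(x)=(R+x)^k-x^k$.

Before this, $F_k\le R^k\le\varphi(f_i)$. The difference of the estimates after and before is therefore $(1\pm3\epsilon)\varphi(f_i)$, with probability at least $0.98$. On $[0,R]$ we have $\varphi'/\varphi\ge k/(4R)\ge12\epsilon$, so this difference determines $f_i$. Apply Fano's inequality to each of the $n$ independent coordinates. □

The last lemma produces the pole. Planting tuples, and adding up information over different time scales, are ideas of Braverman and Zamir [4].

**Lemma 6.4.** *If $2\le k\le3$ and $T\ge C$, then $S=\Omega(n\Lambda/T^2)$.*

*Proof.* Let $X$ be uniform in $[n]^n$, and let $M_e$ be the memory state after $e$ updates. We also condition on the coins tossed at each step, so $M_e$ is a function of $X_{\le e}$. For a power of two $w\le e/2$, put

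$$I_w(e)=I\big(X_{(e-2w,\,e-w]};\ M_e\ \big|\ X_{\le e-2w}\big).$$

The intervals for different $w$ are disjoint. The chain rule gives

$$\sum_wI_w(e)\le S\qquad\text{for every }e.\tag{8}$$

Choose constants $C_1\gg C_2\gg1$, and let $n'$ be the largest power of two not exceeding $n/4$. For each power of two $t\in[C_1,T]$, put

$$R=\lfloor t/(C_2\epsilon)\rfloor,\qquad d=\lceil n/R^k\rceil,\qquad w=n'/t,\qquad\Gamma=tdR^{k-1}.$$

Then $n\le dR^k\le2n$, $d\le w$, and $\Gamma\ge C_2\epsilon n\ge C_2\sqrt n$.

*The protocol.* Fix an offset $o\in\{0,\dots,2w-1\}$. Player $s\in[t]$ privately generates the block of $2w$ updates that ends at $e_s=o+2ws$. The first player also generates $X_{\le o}$. The transcript is $(M_o,M_{e_1},\dots,M_{e_t})$.

Let $Q\in[n]^d$ be uniform and public. The first half of each block contains $\lfloor w/d\rfloor$ disjoint $d$-tuples of positions. A player whose bit is $1$ overwrites a uniformly random one of them with $Q$. A referee takes the last state, reads the rest of $X$, and appends $R$ copies of $Q$.

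*The referee distinguishes $\mathbf 0$ from $\mathbf 1$.* Let $x$ and $\nu$ be the frequency vectors of $X$ and $Q$. Since $k\le3$, the quantity $F_k(x)$ has mean $\mu=O(n)$. By the Efron–Stein inequality its variance is $O(n)$. Also $EF_k(\nu)=O(d)$. So the number $F=\mu+R^kF_k(\nu)$, which the referee knows, is $O(n)$ with probability $0.99$.

On input $\mathbf 0$, the final moment is at most

$$F_k(x)+R^kF_k(\nu)+C\sum_i\big(x_i(R\nu_i)^{k-1}+x_i^{k-1}R\nu_i\big).$$

The last term has mean $O(dR^{k-1})=O(\Gamma/t)$. The moment is thus at most $F+\Gamma/10$ with probability $0.98$.

On input $\mathbf 1$, let $x'$ count the updates of $X$ that were not overwritten. The final moment is at least

$$F_k(x')+(R+t)^kF_k(\nu)\ge F_k(x')+R^kF_k(\nu)+2\Gamma.$$

The nonnegative difference $F_k(x)-F_k(x')$ has mean $O(td)=O(\Gamma/R)$. The moment is thus at least $F+\Gamma$ with probability $0.98$.

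For large $C_2$ we have $\epsilon F\le\Gamma/10$ with probability $0.99$. Comparing the estimate with $F+\Gamma/2$ therefore distinguishes the inputs. By Fact 6.1, $\sum_sE\,\mathsf h^2(\Pi_{\mathbf 0},\Pi_{\mathbf e_s})=\Omega(1)$.

*Information.* On input $\mathbf e_s$, averaged over $Q$, the stream is still uniform. Hence the average of $\Pi_{\mathbf e_s}$ over $Q$ is $\Pi_{\mathbf 0}$, and $E\,\mathsf h^2(\Pi_{\mathbf 0},\Pi_{\mathbf e_s})=O(I(Q;\Pi))$.

In this experiment $Q$ is a random one of $\lfloor w/d\rfloor$ independent tuples in the first half of block $s$. So $I(Q;\Pi)$ is at most $1/\lfloor w/d\rfloor$ times the information in $\Pi$ about that half. The earlier states are independent of that half, and the later states depend on it only through $M_{e_s}$. This information therefore equals $I_w(e_s)$. It follows that $\sum_sI_w(e_s)=\Omega(w/d)$.

The positions $e_s\le n$ are distinct for all pairs $(o,s)$. Summing over the $2w$ offsets gives $\sum_eI_w(e)=\Omega(w^2/d)$. Now sum over $t$ and use (8):

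$$S=\Omega\Big(\sum_t\frac{n}{t^2d}\Big)=\Omega\Big(\frac n{T^2}\sum_t(t/T)^{k-2}\Big).$$

The last sum runs over the powers of two in $[C_1,T]$. It is $\Omega(\min\{1/(k-2),\log T\})=\Omega(\Lambda)$. □

**Theorem 6.5.** *Let $k\ge2$, $0<\epsilon\le1/10$ and $m\ge Cn(1+1/T)$. Every one-pass algorithm that approximates $F_k$ uses $\Omega(B\Lambda)$ bits, even if its random bits are free. The constants are absolute.*

*Proof.* If $k>3$ or $T<C$, then $\Lambda=O(1)$, and Lemmas 6.2 and 6.3 give $\Omega(B)$. Otherwise apply Lemma 6.4. All the streams used have length $O(n(1+1/T))$. □
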